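\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
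\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bG}{\mathbf G}
\newcommand{\bV}{\mathbf V}
\newcommand{\bM}{\mathbf M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\BB}{\mathrm B}
\newcommand{\WL}{\widetilde W_{\mathcal L}^\circ}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ct}{ct}

\title{Endoscopy as a nearby cycles functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the endoscopic group of a reductive group $G$ attached to a character sheaf whose order is a power of $p$. We construct a smooth $p$-adic model of $G$ whose special fibre is an extension of $H$ by a unipotent group. It carries a multiplicative gerbe which is trivial on the generic fibre and of Heisenberg type on the special fibre. We prove that nearby cycles give a monoidal equivalence from the neutral block of the monodromic affine Hecke category of $G$ to the neutral block of the affine Hecke category of $H$. The proof uses no Soergel bimodules and applies to sheaves of spectra. It follows that endoscopy holds over the $\ell$-complete sphere, with roots of unity adjoined, for every character sheaf of order prime to $\ell$.
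\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hecke categories}
Let $G$ be a split connected reductive group, with maximal torus $T$, Borel subgroup $B\supset T$ and root system $\Phi$. Let $I$ be the Iwahori subgroup of the loop group $LG$. A rank one character sheaf $\cL$ on $T$ determines the monodromic affine Hecke category $\cD(G,\cL)$, whose objects are sheaves on $LG$ that are $(I,\cL)$-equivariant on both sides. It also determines the endoscopic group $H_\cL$, with maximal torus $T$ and roots
\[\Phi_\cL=\{\alpha\in\Phi:(\alpha^\vee)^*\cL\text{ is trivial}\}.\]
The block $\cD^\circ(G,\cL)$ containing the unit is monoidally equivalent to the corresponding block $\cD^\circ(H_\cL)$ for $H_\cL$ with trivial monodromy. For $\overline{\mathbb Q}_\ell$-sheaves this is the theorem of Li \cite{Li}, which extends the theorem of Lusztig and Yun \cite{LY} on finite Hecke categories.

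Both theorems are proved by describing the two sides in terms of Soergel bimodules. As Lusztig and Yun point out, the first difficulty is that there need be no homomorphism relating the two groups: $SO_{2d}$ is an endoscopic group of $Sp_{2d}$. Two questions are left open. Is there a geometric operation on sheaves which produces the equivalence? And is endoscopy a property of ordinary cohomology, or of the underlying stable homotopy types? Soergel's method relies on Chern classes, which do not exist over the sphere spectrum. This paper answers both questions.

\subsection{Results}
Fix a prime $\ell$ and a finite coefficient ring $\Lambda$ of residue characteristic $\ell$. It may be an ordinary ring or a ring spectrum (Section \ref{coeff}). Let $\cL$ have order dividing an integer $n$ prime to $\ell$. For a prime $p\ne\ell$, write $\cL=\cL_p\otimes\cL'$, where $\cL_p$ has $p$-power order and $\cL'$ has order prime to $p$. Put $H=H_{\cL_p}$ and $k=\overline{\F}_p$. Let $K$ be a sufficiently large finite extension of $W(k)[1/p]$, with ring of integers $O$.

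\begin{thm}\label{main}
There is a smooth affine group scheme $\cG$ over $O$ with generic fibre $G_K$, and a multiplicative gerbe on $\cG$, with the following properties.
\begin{enumerate}
\item The special fibre $\cG_k$ is an extension of $H_k$ by a commutative unipotent group $\cV$. The gerbe is trivial on $G_K$, and its commutator pairing on $\cV$ is nondegenerate.
\item The gerbe induces one on $L\cG$. The twisted Hecke category of the generic fibre is $\cD(G_{\overline K},\cL)$. That of the neutral component of the special fibre is monoidally equivalent to the part of $\cD(H_k,\cL')$ supported on the neutral component of $LH_k$.
\item The nearby cycles functor is a monoidal equivalence
\[\Psi:\cD^\circ(G_{\overline K},\cL)\xrightarrow{\ \sim\ }\cD^\circ(H_k,\cL').\]
It commutes with extension of $\Lambda$. It preserves standard and costandard objects up to twisting by rank one local systems on $\BB T$. If $\Lambda$ is a field, these twists are trivial and $\Psi$ is perverse $t$-exact.
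\item Let $\cF$ be any $\cL$-monodromic sheaf with bounded support on the affine flag variety of $G_{\overline K}$, with no equivariance on the left. Then nearby cycles satisfy $\Psi(\cF\star\cK)\cong\Psi(\cF)\star\Psi(\cK)$ for all $\cK\in\cD^\circ(G_{\overline K},\cL)$.
\end{enumerate}
\end{thm}

There is no restriction on $p$ or on the type of $G$. Removing the primes dividing $n$ one at a time gives the next theorem. Let $\Sph=\Sph_\ell[\mu_n]$ be the $\ell$-complete sphere spectrum with a primitive $n$-th root of unity adjoined. If $n$ divides $\ell-1$, this is the $\ell$-complete sphere itself.

\begin{thm}\label{sphere}
Over any algebraically closed field in which $n\ell$ is invertible, there is a monoidal equivalence
\[\cD^\circ(G,\cL)\simeq\cD^\circ(H_\cL)\]
with coefficients in $\Sph$, and with coefficients in any finite coefficient ring. It restricts to an equivalence between the neutral blocks of the finite Hecke categories.
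\end{thm}

Here is a consequence which does not mention categories. Let $\WL$ be the (non-extended) affine Weyl group of $H_\cL$. Write $|w|$ and $|w|_\cL$ for the lengths of $w\in\WL$ in the affine Weyl groups of $G$ and of $H_\cL$. Given $w_1,\dots,w_r,v\in\WL$, let $Z_G$ be the fibre over a lift of $v$ of the multiplication map
\[Iw_1I\times^I\cdots\times^IIw_rI\longrightarrow LG.\]
This is a braid variety, and $\cL$ defines a local system on it. Let $Z_{H_\cL}$ be the analogous variety for $H_\cL$.

\begin{cor}\label{braid}
Put $d=\sum_i(|w_i|-|w_i|_\cL)-(|v|-|v|_\cL)$. There is an equivalence of $\Sph$-module spectra
\[R\Gamma_c(Z_G,\cL)\simeq R\Gamma_c(Z_{H_\cL},\Sph)[-d].\]
\end{cor}

Thus the two sides agree in every homology theory, compatibly with stable operations such as the Steenrod operations.

\subsection{Earlier work}
The theorems of \cite{LY,Li} have been extended to modular and integral coefficients and to Kac--Moody groups by Gouttard \cite{Go}, Eberhardt--Eteve \cite{EE} and Sandvik \cite{Sa}. Dhillon, Li, Yun and Zhu \cite{DLYZ} treat all blocks, twisted loop groups and central extensions. All of these works use Soergel bimodules. Soergel bimodules over complex oriented ring spectra appear in \cite{Liu}.

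For ordinary coefficient rings, the existence of some equivalence is therefore known. What is new is the degeneration of $G$ to $H$, the realization of endoscopy by a functor defined on all sheaves, and the statement for spectra. We do not treat mixed structures, non-neutral blocks or central extensions, and we do not compare $\Psi$ with the earlier equivalences.

Several ingredients are borrowed. The degeneration of Kummer theory to Artin--Schreier theory is that of Oort, Sekiguchi and Suwa \cite{OSS}. In rank one our picture is close to the stable reduction of Fermat curves \cite{CM}. The shape of $\cG$ is modelled on Roche's principal series types \cite{Ro}, and Xia \cite{Xia} compares Hecke categories of positive depth with those of smaller groups. Section \ref{special} is a form of the geometric Weil representation \cite{GH,LL,GL}. The use of nearby cycles as a monoidal functor goes back to Gaitsgory \cite{Ga}, and we handle them as in \cite{HS}. Friedlander \cite{Fr} used phenomena in bad characteristic to obtain homotopy equivalences away from $p$.

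\subsection{Method of proof}
Take $G=SL_2$ and $\cL$ of order $p$. Let $\lambda=\zeta-1$, where $\zeta$ is a primitive $p$-th root of unity. Extracting a $p$-th root of a function congruent to $1$ modulo $\lambda^p$ is an \'etale operation. Let $\cG$ be the group of matrices whose off-diagonal entries are divisible by $\lambda^{p/2}$. On $\cG$ the upper left entry $a$ is multiplicative modulo $\lambda^p$. So the $p$-th roots of $a(g)a(g')/a(gg')$ form a $2$-cocycle with values in \'etale torsors. It is a coboundary on the generic fibre, and a Heisenberg cocycle on the special fibre.

In Section \ref{contraction} we do the same for any $G$. We shrink the root subgroups which do not belong to $H$, and replace $a$ by a generalized minor. The result is a group even when $H$ is not a subgroup of $G$, because the structure constants which obstruct the inclusion are divisible by $p$. In Section \ref{loops} we carry the gerbe to the loop group, and prove that the elementary intertwiners are invertible over $O$. In Section \ref{special} we remove the Heisenberg group from the special fibre by constructing a Weil representation.

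The flag variety of $\cG$ is not proper, so nearby cycles do not commute with convolution for the usual reason. Section \ref{final} uses the invertibility of the intertwiners in place of properness.

\section{Notations and conventions}

\subsection{Coefficients}\label{coeff}
A \emph{finite coefficient ring} is a connective $E_\infty$-ring $\Lambda$ such that $\bigoplus_i\pi_i\Lambda$ is finite and $\pi_0\Lambda$ is local, with residue field $\kappa$ of characteristic $\ell$. A reader interested only in ordinary sheaves may take $\Lambda=\kappa$.

For a quasi-compact quasi-separated $\Z[1/\ell]$-scheme $S$, let $D(S)$ be the left completion of the $\infty$-category of \'etale sheaves of $\Lambda$-modules. Each such sheaf has a finite functorial filtration whose graded pieces are shifts of its tensor product with $\kappa$. Hence $-\otimes_\Lambda\kappa$ is conservative. Proper and smooth base change, the projection formula, Poincar\'e duality, constructibility and descent along proper surjections all reduce to the case of $\kappa$. In particular $D$ is a six-functor formalism \cite[\S3.3]{HM}. We extend it to stacks by taking limits.

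\emph{Lisse} means locally constant with perfect stalks. The invertible objects of $D$ form an \'etale sheaf $\Pic$. Its homotopy sheaves are the constant sheaves
\begin{equation}\label{pic}
\Z,\quad(\pi_0\Lambda)^\times,\quad\pi_1\Lambda,\quad\pi_2\Lambda,\quad\dots.
\end{equation}

The ring $\Sph$ is pro-represented by a tower of finite coefficient rings: take the tower of \cite[Lemma 8.1.2.2]{Lu} and truncate it. As usual for $\ell$-adic sheaves, constructible $\Sph$-sheaves are compatible systems of constructible sheaves over this tower.

\subsection{Sheaves of categories}
Let $\bM(S)$ be the presentable $2$-category of kernels of $D$ over $S$, for a fixed cutoff cardinal; see \cite[\S4]{HM}, \cite{Sch} and \cite[Definition 2.1.6]{RC}. It is symmetric monoidal and functorial in $S$. We use the following properties.
\begin{itemize}
\item Each separated $S$-scheme $Z$ of finite presentation defines an object $[Z]$. We have $\Hom([Z],[Z'])=D(Z\times_SZ')$, and composition is convolution of kernels.
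\item The functors $\Hom([Z],-)$ preserve colimits and are jointly conservative.
\item Pullback along $f:Z\to S$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula, and $f_\sharp1=[Z]$.
\end{itemize}
If $f$ is an \'etale cover, the colimit of the objects given by its \v Cech nerve is $1$, by \'etale descent for $D$. With base change and the projection formula, this gives \'etale descent for $\bM$. We extend $\bM$ to higher \'etale stacks by limits. The objects locally equivalent to $1$ form the stack $\BB\Pic$.

Suppose that $f:Y\to X$ is, locally on $X$, a colimit of separated schemes of finite presentation. Taking the colimit of the left adjoints shows that $f_\sharp$ still exists and has the same two properties. We put $[Y]=f_\sharp1$, so that $\Hom([Y],1)=D(Y)$. In our applications the fibres of $f$ are ind-schemes or finite gerbes over them. A morphism $[Y]\to[Y']$ is \emph{bounded} if, locally on $X$, it sends each finite type piece of $Y$ into a finite type piece of $Y'$. Bounded morphisms are the sheaves on $Y\times_XY'$ whose support is bounded over $Y$.

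\subsection{Gerbes}
Let $\mu$ be a constant cyclic group of order prime to $\ell$, and $\psi:\mu\to(\pi_0\Lambda)^\times$ a character. By \eqref{pic}, $\psi$ lifts uniquely to the spectrum of units of $\Lambda$. So every $\mu$-torsor gives a rank one local system.

A \emph{multiplicative gerbe} on a group $\Gamma$ is a homomorphism $\Gamma\to\BB^2\mu$. Its fibre $\widetilde\Gamma$ is a central extension of $\Gamma$ by $\BB\mu$. A \emph{splitting} over a subgroup is a homomorphic lift of that subgroup to $\widetilde\Gamma$. Two splittings differ by a multiplicative $\mu$-torsor. A sheaf on a $\mu$-gerbe is \emph{twisted} if $\mu$ acts on it by $\psi$. Likewise, objects of $\bM(\BB\widetilde\Gamma)$ decompose under $\mu=\pi_2(\BB\widetilde\Gamma)$, and we write $[Y]_\psi$ for the summand of $[Y]$ with character $\psi$.

Given a splitting over a subgroup $\Gamma'$, the \emph{twisted Hecke category} is the monoidal category of bounded endomorphisms of $[\BB\Gamma']_\psi$ in $\bM(\BB\widetilde\Gamma)$. Its objects are the $\Gamma'$-equivariant twisted sheaves on $\Gamma/\Gamma'$ with bounded support. Pullback along a change of base scheme is a monoidal functor of these categories.

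\subsection{Monodromic Hecke categories}
Fix an injective character $\psi:\mu_n\to(\pi_0\Lambda)^\times$. Choose $\xi\in X^*(T)$ such that $\cL$ comes from the torsor of $n$-th roots of $\xi$, and put $\xi_\alpha=\langle\xi,\alpha^\vee\rangle$. Then $\alpha\in\Phi_\cL$ if and only if $n\mid\xi_\alpha$.

Work over an algebraically closed field in which $n\ell$ is invertible. The category $\cD(G,\cL)$ is the twisted Hecke category of the trivial gerbe on $LG$, split over $I$ by the torsor of $n$-th roots of $\xi$. Its constructible objects supported on $I$ form the category $\Loc$ of lisse sheaves on $\BB T$.

For $w\in\WL$, let $\Delta_w$ be the $!$-extension of the rank one equivariant local system on $IwI$ defined by $\cL$, shifted by $|w|$. The \emph{neutral block} $\cD^\circ(G,\cL)$ consists of the constructible objects whose stalks vanish outside these double cosets. It is generated under shifts and cones by the objects $\Delta_w\star E$ with $E\in\Loc$.

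\begin{lem}\label{standard}
The object $\Delta_w$ is invertible, and $\nabla_w:=(\Delta_{w^{-1}})^{-1}$ is the $*$-extension of an invertible sheaf on $IwI$. The neutral block is closed under convolution. A constructible object belongs to it if and only if its costalks vanish outside $\WL$.
\end{lem}

\begin{proof}
For $\Lambda=\kappa$ these are the standard consequences of the rank one convolution formulas; see \cite[\S5]{Li}, and \cite[\S3]{Sa} for modular coefficients. Invertibility for general $\Lambda$ follows from the proof of Proposition \ref{intertwiner}, which also applies over a field. The remaining assertions concern the vanishing or invertibility of stalks and costalks, so they can be checked after tensoring with $\kappa$.
\end{proof}

\begin{lem}\label{criterion}
Let $(G_1,\cL_1)$ and $(G_2,\cL_2)$ have the same torus and the same based root system $\Phi_\cL$, possibly over different fields. Let $F:\cD^\circ(G_1,\cL_1)\to\cD(G_2,\cL_2)$ be an exact monoidal functor which restricts to an equivalence on $\Loc$. Suppose that the stalks of $F(\Delta_w)$ vanish outside the double coset of $w$, for all $w\in\WL$. Then $F$ is an equivalence onto $\cD^\circ(G_2,\cL_2)$. It preserves $\Delta_w$ and $\nabla_w$ up to convolution with invertible objects of $\Loc$.
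\end{lem}

\begin{proof}
By hypothesis $F(\Delta_w)=\Delta_w\star E_w$ for a sheaf $E_w$ on $\BB T$. It is invertible because $F(\Delta_w)$ is. Taking inverses gives the statement for $\nabla_w$. It remains to prove full faithfulness, since the image then contains the generators.

It suffices to consider $\Hom(\Delta_w\star E,\nabla_v\star E')$. For $v\ne w$ it vanishes before and after applying $F$. For $v=w$ there is a triangle
\[\Delta_w\star E''\to\nabla_w\star E'\to C,\]
where $C$ is an extension of objects $\nabla_u\star E'''$ with $u\ne w$, by Lemma \ref{standard}. So we may replace $\nabla_w\star E'$ by $\Delta_w\star E''$. As $\Delta_w$ is invertible, the claim reduces to full faithfulness on $\Loc$.
\end{proof}

\section{Contraction to the endoscopic group}\label{contraction}

In this section we construct $\cG$ and its gerbe, and prove Theorem \ref{main}(1).

Write $n=Nn'$, where $N$ is a power of $p$ and $p\nmid n'$. We allow $N=1$. The roots of $H$ are $\Phi_H=\{\alpha:N\mid\xi_\alpha\}$. Normalize the valuation of $K$ by $v(p)=1$. We assume that $K$ contains the $pn$-th roots of unity, and $\mu_N$ always denotes the \emph{constant} group $\mu_N(K)$. Let $\zeta$ be a primitive $p$-th root of unity and $\lambda=\zeta-1$. When $N>1$, we write $\AS(f)$ for the $\mu_N$-torsor on a $k$-scheme induced from the cover $w^p-w=f$ along $\Z/p\to\mu_N$, $1\mapsto\zeta$.

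Let $p^{o(\alpha)}$ be the order of $\xi_\alpha$ in $\Z/N$. Put $\pi_\alpha=1$ for $\alpha\in\Phi_H$. Otherwise choose $\pi_\alpha=\pi_{-\alpha}\in O$ with
\[\pi_\alpha^2=p^{o(\alpha)-1}\lambda^p.\]
Thus $v(\pi_\alpha)=\varphi(o(\alpha))$, where $\varphi(0)=0$ and $\varphi(i)=\frac12\bigl(i+\frac1{p-1}\bigr)$ for $i\ge1$.

\subsection{From Kummer to Artin--Schreier}

\begin{lem}\label{KAS}
The torsor of $N$-th roots of $(1+\pi_\alpha^2y)^{\xi_\alpha}$ extends from the generic fibre to a $\mu_N$-torsor on $\{1+\pi_\alpha^2y\ne0\}\subset\A^1_O$. It is trivial if $\alpha\in\Phi_H$. Otherwise its special fibre is $\AS(cy)$ for some $c\in\F_p^\times$.
\end{lem}

\begin{proof}
The case $\alpha\in\Phi_H$ is clear. Let $o=o(\alpha)\ge1$. The torsor is induced, along an injection $\mu_{p^o}\to\mu_N$, from the torsor of $p^o$-th roots of $1+\pi_\alpha^2y$.

Since $p/\lambda^{p-1}$ reduces to $-1$ in $k$, we have $(1+\lambda w)^p=1+\lambda^pf_1(w)$ with $f_1\in O[w]$ reducing to $w^p-w$. If $v(\varpi)>1/(p-1)$, then $(1+\varpi u)^p=1+p\varpi u'$ with $u'\in O[u]$ reducing to $u$. By induction,
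\[(1+\lambda w)^{p^o}=1+\pi_\alpha^2f(w),\]
where $f\in O[w]$ reduces to $w^p-w$. The map $y=f(w)$ is \'etale and surjective along the special fibre, and it trivializes the torsor. So the torsor extends. On the special fibre, replacing $w$ by $w+i$ multiplies the root $1+\lambda w$ by $\zeta^i$. This identifies the special fibre.
\end{proof}

\subsection{The group scheme}
Fix a Chevalley system $u_\alpha:\mathbb G_a\to G$. Let $\alpha\ne\pm\beta$ be roots and $\gamma=i\alpha+j\beta$ a root with $i,j>0$. The commutator of $u_\alpha(r)$ and $u_\beta(s)$ has a factor $u_\gamma(Cr^is^j)$, where $|C|\in\{1,2,3\}$.

Let $d_\alpha\in\{1,2,3\}$ be the squared length of $\alpha$, normalized to be $1$ on the short roots of each component. Let $d'_\alpha$ be its prime-to-$p$ part, and put $\epsilon(\alpha)=d'_\alpha\xi_\alpha\in\Z/N$.

\begin{lem}\label{inequality}
We have $v(C\pi_\alpha^i\pi_\beta^j)\ge v(\pi_\gamma)$. If equality holds, then $\alpha$ or $\beta$ lies in $\Phi_H$. If equality holds, $p$ is odd and $\gamma\notin\Phi_H$, then $\epsilon(\gamma)$ equals $\epsilon(\alpha)$ or $\epsilon(\beta)$.
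\end{lem}

\begin{proof}
We have
\begin{equation}\label{coroot}
\gamma^\vee=\frac{id_\alpha}{d_\gamma}\alpha^\vee+\frac{jd_\beta}{d_\gamma}\beta^\vee.
\end{equation}
Inspection of the rank two root systems shows that the coefficients are integers unless $\alpha,\beta$ are short and $\gamma$ is long. In that case $C=\pm d_\gamma$. So $C\gamma^\vee\in\Z\alpha^\vee+\Z\beta^\vee$ always. With $o=\max(o(\alpha),o(\beta))$, it follows that $o(\gamma)\le o+v(C)$.

The increments of $\varphi$ are positive and at most $1$. They are less than $1$ if $p$ is odd. Therefore
\[v(\pi_\gamma)\le\varphi(o+v(C))\le v(C)+\varphi(o)\le v(C)+iv(\pi_\alpha)+jv(\pi_\beta).\]
The last inequality is strict unless $\alpha$ or $\beta$ lies in $\Phi_H$.

Suppose that equality holds throughout, with $p$ odd, $\gamma\notin\Phi_H$ and, say, $\beta\in\Phi_H$. Then $v(C)=0$, $i=1$ and $o(\gamma)=o(\alpha)>0$. The coefficients in \eqref{coroot} are $p$-integral, so $\xi_\gamma\equiv(d_\alpha/d_\gamma)\xi_\alpha$ modulo $N$. As the orders agree, $d_\alpha/d_\gamma$ is a $p$-adic unit. Hence $\epsilon(\gamma)=\epsilon(\alpha)$.
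\end{proof}

Put $x_\alpha(r)=u_\alpha(\pi_\alpha r)$. By the lemma, the commutator formulas for the $x_\alpha$ have coefficients in $O$. We also have
\begin{equation}\label{rankone}
x_\alpha(r)x_{-\alpha}(s)=x_{-\alpha}(s/z)\,\alpha^\vee(z)\,x_\alpha(r/z),\qquad z=1+\pi_\alpha^2rs.
\end{equation}
These facts say that $T_O$ and the $x_\alpha$ form a schematic root datum in the sense of \cite[\S3.1]{BT}. By \cite[\S\S3.8--3.9]{BT}, there is a smooth affine model $\cG$ of $G_K$ with connected fibres and the following properties. The torus $T$ and the $x_\alpha$ are closed subgroups. For each Borel subgroup $B'\supset T$ of $G$, the product of its root subgroups, in any order, is a closed subgroup $\cU_{B'}$. The product $\cU_{B'}^-\times T\times\cU_{B'}$ is an open subscheme $\Omega_{B'}$ of $\cG$.

We write $\cB'=T\cU_{B'}$, and $\cB$ when $B'=B$.

\begin{prop}\label{fibre}
The unipotent radical of $\cG_k$ is the commutative group $\cV=\prod_{\alpha\notin\Phi_H}x_\alpha$, and $\cG_k/\cV=H_k$.
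\end{prop}

\begin{proof}
The torus $T_k$ is maximal in $\cG_k$. Its nonzero weights on the Lie algebra are the elements of $\Phi$, each with multiplicity one. If $\alpha\notin\Phi_H$, then $x_\alpha$ and $x_{-\alpha}$ commute in $\cG_k$ by \eqref{rankone}. So $\alpha$ is not a root of the reductive quotient. If $\alpha\in\Phi_H$, the same formula shows that $\alpha$ is a root of the reductive quotient, with coroot $\alpha^\vee$. This determines the quotient and the radical. The radical is commutative by Lemma \ref{inequality}.
\end{proof}

\begin{exmp}
Let $G=Sp_{2d}$, let $N=2$, and let $\Phi_H$ consist of the short roots. Then $\pi_\alpha=\pm2$ for long $\alpha$. In characteristic two $SO_{2d}$ is a subgroup of $Sp_{2d}$, and $\cG(O)$ consists of the symplectic matrices whose reduction modulo $2$ lies in $SO_{2d}$.
\end{exmp}

\subsection{The gerbe}\label{gerbe}
Let $j$ denote the inclusion of the generic fibre, and let $\fF$ be the fibre of $\BB^2\mu_N\to j_*\BB^2\mu_N$. It classifies gerbes together with a trivialization on the generic fibre.

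For a smooth $O$-scheme $Y$ we have $j_*\mu_N=\mu_N$. Hence the space $\fF(Y)$ is discrete and equals $\Gamma(Y,R^1j_*\mu_N)$. A torsor on $Y_K$ has a class in this group, which vanishes exactly when the torsor extends over $Y$. For a unit $f$, let $\{f\}$ be the class of its torsor of $N$-th roots. By purity of the branch locus, a section of $R^1j_*\mu_N$ which vanishes near the generic points of $Y_k$ is zero.

Let $\Gamma$ be a smooth or pro-smooth group over $O$. By discreteness, a multiplicative gerbe on $\Gamma$ with a generic trivialization is the same as a section $\chi\in\fF(\Gamma)$ satisfying $\chi(gg')=\chi(g)+\chi(g')$. If $\chi$ is the class of a multiplicative torsor on $\Gamma_K$, the gerbe has a unique splitting which differs from the generic trivialization by that torsor.

Let $\delta_{B'}$ be the unit on $\Omega_{B'}$ given by $\delta_{B'}(u^-hu)=\xi(h)$.

\begin{prop}\label{chi}
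There is a section $\chi\in\fF(\cG)$ with $\chi(gg')=\chi(g)+\chi(g')$, whose restriction to each $\Omega_{B'}$ is $\{\delta_{B'}\}$.
\end{prop}

\begin{proof}
By purity, every identity between classes can be checked near the generic points of the special fibre.

Let $B',B''$ be adjacent, and let $\alpha$ be the root of $B'$ which is not a root of $B''$. A generic point of $\cG$ can be written as $u^-x_\alpha(r)x_{-\alpha}(s)hu$, where $u^-$ is negative and $u$ is positive for both Borel subgroups. By \eqref{rankone}, $\delta_{B'}/\delta_{B''}=(1+\pi_\alpha^2rs)^{\xi_\alpha}$. Lemma \ref{KAS} gives $\{\delta_{B'}\}=\{\delta_{B''}\}$. So all these classes agree generically with a single class $\chi_0$.

For any root $\alpha$, choose $B'$ for which $\alpha$ is negative. Then $\delta_{B'}(x_\alpha(r)g)=\delta_{B'}(g)$, so $\chi_0(x_\alpha(r)g)=\chi_0(g)$ generically on $\mathbb G_a\times\cG$. Also $\chi_0(hg)=\{\xi(h)\}+\chi_0(g)$ for $h\in T$. A point of $\Omega_B$ is a product of root elements and an element of $T$. Applying these identities one factor at a time gives
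\[\{\delta_B(gg')\}=\{\delta_B(g)\}+\{\delta_B(g')\}\]
generically, and hence wherever $g,g',gg'\in\Omega_B$.

For $g\in\Omega_B(O)$, consider the class of $g'\mapsto\delta_B(gg')/\delta_B(g)$ on $g^{-1}\Omega_B$. It agrees generically with $\chi_0$. These open sets cover $\cG_k$, so the classes glue to a section $\chi$. Both required identities hold generically, and therefore everywhere.
\end{proof}

We obtain a multiplicative gerbe on $\cG$, trivialized on $G_K$. Over each $\cB'$ it has a \emph{standard splitting}, given on the generic fibre by the $N$-th roots of $\xi$. By uniqueness, the standard splittings agree on $T$ and on common root subgroups.

The commutator of the gerbe on $\cV$ is a bimultiplicative torsor $b$ on $\cV\times\cV$. Write $v_\alpha$ for the coordinates on $\cV$.

\begin{lem}\label{commutator}
There are constants $c_\alpha\in\F_p^\times$ such that
\[b(v,v')=\AS\Bigl(\sum_{\alpha\notin\Phi_H}c_\alpha v_\alpha v'_{-\alpha}\Bigr).\]
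\end{lem}

\begin{proof}
If $\alpha+\beta\ne0$, then $x_\alpha$ and $x_\beta$ lie in a common $\cB'$, over which the gerbe splits. So $b$ is trivial on $x_\alpha\times x_\beta$.

Now lift the two sides of \eqref{rankone} by the standard splittings. The lifts differ by a torsor on $\{z\ne0\}\subset\A^2_O$. On the generic fibre only the factor $\alpha^\vee(z)$ contributes, and we get the $N$-th roots of $z^{\pm\xi_\alpha}$. On the special fibre $z=1$, so the torsor is the commutator. Lemma \ref{KAS} computes it.
\end{proof}

\subsection{A splitting on the special fibre}
The next lemma depends on the fact that the gerbe has $p$-power order in characteristic $p$.

\begin{lem}\label{acyclic}
Let $Y$ be the flag variety of $H_k$, or the neutral component $\Fl_H^\circ$ of its affine flag variety. For every $k$-scheme $S$ and finite abelian $p$-group $A$, the map $R\Gamma(S,A)\to R\Gamma(Y\times S,A)$ is an isomorphism.
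\end{lem}

\begin{proof}
Each Schubert variety in $Y$ is proper and is paved by affine spaces, exactly one of which is a point. In characteristic $p$ we have $R\Gamma_c(\A^d,A)=0$ for $d>0$. Apply proper base change and pass to the limit.
\end{proof}

We define a set of roots $P$ and an integer $m$. If $p=2$, let $P=\Phi\setminus\Phi_H$ and $m=2$. If $p$ is odd, choose one element of each pair $\pm e$ of nonzero elements of $\Z/N$. Let $P$ consist of the roots $\alpha$ for which $\epsilon(\alpha)$ is chosen, so that $\Phi\setminus\Phi_H=P\sqcup-P$, and let $m=1$. In both cases $b^m$ is trivial on $\cV_P=\prod_{\alpha\in P}x_\alpha$.

\begin{lem}\label{Q}
There is a subgroup $\cQ\subset\cG_k$, generated by $T$ and the $x_\alpha$ with $\alpha\in\Phi_H\cup P$, which is an extension of $H_k$ by $\cV_P$. The $m$-th power of the gerbe has a splitting over $\cQ$ which agrees with the standard one on $\cQ\cap\cB_k$.
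\end{lem}

\begin{proof}
For $p=2$ take $\cQ=\cG_k$. For odd $p$, enlarge $O$ and multiply $\pi_\alpha$, for $\alpha\in-P$, by an element of very small positive valuation. The strict inequalities of Lemma \ref{inequality} survive. In a case of equality with $\gamma\in-P$, one of $\alpha,\beta$ lies in $-P$, so the inequality survives as well. We obtain a second model $\cG^\flat$. The evident map of big cells extends to a homomorphism $\cG^\flat\to\cG$ by \cite[1.2.13]{BT}. On the special fibre it kills the $x_\alpha$ with $\alpha\in-P$ and is the identity on the other factors of the big cell. Its image is $\cQ$.

Consider the $m$-th power of the gerbe. Its commutator on $\cV_P$ is trivial, so the standard splittings on the root subgroups multiply to a splitting $\sigma$ over $\cV_P$. For every $B'$, it agrees with the standard splitting on $\cV_P\cap\cB'_k$, as one checks on root subgroups.

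We claim that $\sigma$ is invariant under conjugation by $\cQ$. It suffices to check this on each factor $x_\alpha$ of $\cV_P$, for conjugation by $T$ and by each $x_\beta\subset\cQ$. For $\beta\in P$ it follows from the triviality of $b^m$. In the other cases both subgroups lie in a common $\cB'_k$, and a splitting over a group is invariant under conjugation by that group.

Thus $\sigma(\cV_P)$ is normal in the central extension of $\cQ$. The quotient is a multiplicative $\mu_N$-gerbe on $H_k$. The standard splitting on $\cQ\cap\cB_k$ descends to a splitting over the Borel subgroup $B_H$. By Lemma \ref{acyclic}, the map $\BB B_H\to\BB H_k$ induces an isomorphism on $\mu_N$-cohomology. So this splitting extends to $H_k$, and we pull it back to $\cQ$.
\end{proof}

\section{The loop group}\label{loops}

In this section we put a gerbe on $L\cG$ and construct invertible intertwiners over $O$.

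\subsection{Constant term}
In mixed characteristic, the following map plays the role of a tangential base point on the punctured disc.

\begin{lem}\label{ct}
There is a map
\[\ct:R\Gamma(R((t)),\mu_N)\to R\Gamma(R,\mu_N),\]
natural in the $O$-algebra $R$, which restricts to evaluation at $0$ on $R\Gamma(R[[t]],\mu_N)$ and to evaluation at $\infty$ on $R\Gamma(R[t^{-1}],\mu_N)$. If $R$ is a $k$-algebra, it sends $\AS(\sum f_it^i)$ to $\AS(f_0)$.
\end{lem}

\begin{proof}
\'Etale cohomology with torsion coefficients satisfies formal gluing for arbitrary rings \cite[Theorem 6.4 and Example 6.5]{BM}. So $R\Gamma(R((t)),\mu_N)$ is the pushout of $R\Gamma(R[[t]],\mu_N)$ and $R\Gamma(R[t^{-1}],\mu_N)$ along $R\Gamma(\PP^1_R,\mu_N)$. We need a natural homotopy between the evaluations at $0$ and $\infty$ on the last complex.

By proper base change, it suffices to give a homotopy between the two maps $Rf_*\mu_N\to\mu_N$, where $f:\PP^1_O\to\Spec O$. They agree on $R^0f_*\mu_N$. Moreover $R^1f_*\mu_N=0$ and $R^2f_*\mu_N=j_!\mu_N(-1)$. The obstruction therefore comes from $H^2(K,\Z/N(1))$, which vanishes because $k$ is algebraically closed.

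For the last assertion, separate the negative and the nonnegative powers of $t$.
\end{proof}

Composing $\cG(R((t)))\to\BB^2\mu_N(R((t)))$ with $\ct$ gives a multiplicative gerbe on $L\cG$. It is trivialized on the generic fibre. On the arc group it is pulled back from $\cG$ by evaluation at $0$.

Write $\mu_n=\mu_N\times\mu_{n'}$, and regard this gerbe as a $\mu_n$-gerbe with trivial second component. Let $\bG\subset L\cG$ be the open subgroup obtained by removing the non-neutral components of the special fibre. Its generic fibre is $LG_K$.

\subsection{Iwahori subgroups}
For an affine root $a=\alpha+i$, put $x_a(r)=x_\alpha(rt^i)$. Formula \eqref{rankone} holds with $x_{\pm a}$ in place of $x_{\pm\alpha}$.

An alcove $A$ of $G$ with a vertex at the origin corresponds to a Borel subgroup $B'$. Let $\cI_A$ be the preimage of $\cB'$ in the arc group of $\cG$. Define $\cI_A$ for the other alcoves by conjugating by elements $t^\nu$, $\nu\in X_*(T)$. As a scheme, $\cI_A$ is the product of the arc group of $T$ and the $x_a$ with $a$ positive on $A$. In particular it is pro-smooth, so inclusions between these groups and their coordinate subgroups can be checked on the generic fibre.

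The class of the gerbe in $\fF$ is invariant under conjugation. On $\cI_A$ it is therefore the class of $\cI_A\to T\xrightarrow{\xi}\mathbb G_m$. By Section \ref{gerbe}, the gerbe has a unique splitting over $\cI_A$ given on the generic fibre by the $n$-th roots of $\xi$. Its $\mu_{n'}$-component is the torsor of $n'$-th roots of $\xi$ over $O$. These splittings agree on common pro-smooth subgroups.

Let $A_0$ be the alcove of $B$, and put $\cI=\cI_{A_0}$ and $\cX=\bG/\cI$. The usual construction of affine Grassmannians of smooth affine groups \cite[\S1.2]{Zh} applies over $O$, and shows that $\cX$ is a separated ind-scheme of ind-finite type. For an $O$-algebra $R$, let $\cD_R$ be the twisted Hecke category of $(\bG_R,\cI_R)$. By construction,
\[\cD_{\overline K}=\cD(G_{\overline K},\cL).\]

\subsection{Intertwiners}
Let $A,A'$ be adjacent alcoves, separated by the affine root $a=\alpha+i$ which is positive on $A$. Let $\cI_{AA'}\subset\cI_A$ be the subgroup where the $a$-coordinate vanishes. It is also a subgroup of $\cI_{A'}$. The correspondence $\BB\cI_A\leftarrow\BB\cI_{AA'}\to\BB\cI_{A'}$ over $\BB\widetilde\bG$ defines a bounded morphism
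\[J_{A',A}:[\BB\cI_A]_\psi\to[\BB\cI_{A'}]_\psi.\]

\begin{prop}\label{intertwiner}
The morphism $J_{A',A}$ is an equivalence, with bounded inverse.
\end{prop}

\begin{proof}
First suppose that $\alpha\notin\Phi_\cL$. The composite $J_{A,A'}J_{A',A}$ is the twisted sheaf obtained by $!$-pushforward along
\[\A^2\to\bG/\cI_A,\qquad(r,s)\mapsto x_a(r)x_{-a}(s),\]
where the map is lifted to the gerbe by the splittings. The fibre over the base point is the line $s=0$, with trivial local system. So the restriction of the composite to the base point is invertible.

Any other geometric point of the image is an $\cI_A$-translate of $x_{-a}(s_0)$ with $s_0\ne0$. Apply \eqref{rankone} to $x_a(-r)x_{-a}(s_0)$. It identifies the fibre over this point with
\[\{r:z=1-\pi_\alpha^2rs_0\ne0\}.\]
As in Lemma \ref{commutator}, the local system on the fibre comes from the extension of the torsor of $n$-th roots of $z^{\pm\xi_\alpha}$. There are three cases.
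\begin{itemize}
\item In characteristic zero, it is a nontrivial Kummer sheaf on $\mathbb G_m$.
\item In characteristic $p$ with $\alpha\in\Phi_H$, its $\mu_N$-component is trivial and $n'\nmid\xi_\alpha$. It is again a nontrivial Kummer sheaf on $\mathbb G_m$.
\item In characteristic $p$ with $\alpha\notin\Phi_H$, we have $z=1$. By Lemma \ref{KAS} it is a nontrivial Artin--Schreier character sheaf on $\A^1$.
\end{itemize}
In each case $R\Gamma_c$ vanishes. So the composite is an invertible sheaf on $\BB\cI_A$. The other composite is treated symmetrically.

Now suppose that $\alpha\in\Phi_\cL$. Then $\pi_\alpha=1$, and $T$ and $x_{\pm a}$ generate a split reductive group $M$ over $O$ of semisimple rank one. Let $\cP$ be the semidirect product of $M$ with the pro-unipotent radical of $\cI_{AA'}$. It is generated by $\cI_A$ and $\cI_{A'}$, and its quotient by either is $\PP^1_O$.

Since $n\mid\xi_\alpha$, the torsor of $n$-th roots of $\xi$ extends multiplicatively to $M_K$, and its $\mu_{n'}$-component extends to $M$. The class of its $\mu_N$-component in $\fF(\cP)$ equals that of our gerbe, because they agree on $\cI_A$ and $\cI_{A'}$. So both splittings extend to one splitting over $\cP$. Thus $J_{A',A}$ is induced from the corresponding morphism in $\bM(\BB\cP)$.

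Locally on $\BB\cP$, that morphism is the kernel on $\PP^1\times\PP^1$ given by the fibre of the restriction map from the constant sheaf to the constant sheaf of the diagonal. Both terms have right adjoints, as $\PP^1$ is smooth and proper, so the fibre has one too. The unit and counit are isomorphisms if they are so on geometric fibres with coefficients in $\kappa$. There this is the usual invertibility of the standard sheaf on $\PP^1$.
\end{proof}

\section{The special fibre}\label{special}

In this section we identify $\cD_k$ with a Hecke category of $H$, which proves Theorem \ref{main}(2). Everything is over $k$. Until Section \ref{untwist} we use only the $\mu_N$-components of the gerbe and its splittings.

\subsection{Schr\"odinger models}
A $\cV$-torsor over an affine scheme is trivial. Hence $\bG_k$ is an extension of the neutral component $LH^\circ$ by $\bV=L\cV$. Similarly, $\cI_k$ is an extension of the Iwahori subgroup $I_H$ by $\bV^+=\bV\cap\cI_k$.

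The group $\bV$ has coordinates $v_a$, indexed by the affine roots $a=\alpha+i$ with $\alpha\notin\Phi_H$. By Lemmas \ref{commutator} and \ref{ct}, the commutator on $\bV$ is
\begin{equation}\label{loopcomm}
b(v,v')=\AS\Bigl(\sum_ac_\alpha v_av'_{-a}\Bigr).
\end{equation}
We will use the following fact several times. A twisted equivariant sheaf vanishes at any point whose stabilizer contains a copy of $\mathbb G_a$ acting on the gerbe through a nontrivial character sheaf.

Put
\[\fG=\BB\widetilde\bG_k,\qquad\fH=\BB(LH^\circ),\qquad Y=\BB\cI_k,\qquad X=\BB I_H,\]
and let $\varrho:\fG\to\fH$ be the projection. For $S\to\fH$, the stack $\fG_S=\fG\times_\fH S$ is locally $S\times\BB\widetilde\bV$. The map $Y\to\fG_X$ defines an object
\[\cS=[Y]_\psi\in\bM(\fG_X).\]
Locally it is the category of twisted sheaves on $\bV/\bV^+$ with its action of $\widetilde\bV$. For $y:S\to X$, let $\cS_y\in\bM(\fG_S)$ be its pullback.

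\begin{lem}\label{schrodinger}
Let $S$ be affine, and let $y,y':S\to X$ lift the same map $S\to\fH$.
\begin{enumerate}
\item For separated $S$-schemes $Z,Z'$ of finite presentation, the functor
\[\Hom([Z],[Z'])\to\Hom([Z]\otimes\cS_y,[Z']\otimes\cS_y)\]
is an equivalence.
\item All morphisms between $\cS_y$ and $\cS_{y'}$, after any base change, are supported on a fixed bounded subset.
\item The objects $\cS_y$ and $\cS_{y'}$ are equivalent \'etale locally on $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The statements are local. We may assume that $y$ is the base point and that $y'$ is its translate by some $g\in\bG(S)$.

(1) The target consists of twisted $\bV^+$-equivariant sheaves on $Z\times_SZ'\times\bV/\bV^+$. For positive $a$, the subgroup $x_a\subset\bV^+$ acts trivially on this space. By \eqref{loopcomm}, it acts nontrivially on the gerbe wherever $v_{-a}\ne0$. So the sheaves are supported at the origin of $\bV/\bV^+$. As $\bV^+$ is pro-unipotent, they form the category $D(Z\times_SZ')$.

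(2) For large $i$, the group $t^i\bV^+$ is contained in $g\bV^+g^{-1}$. The two splittings over it differ by a multiplicative torsor, which comes from a finite-dimensional quotient. So they agree after increasing $i$. As in (1), twisted $g\bV^+g^{-1}$-equivariant sheaves on $\bV/\bV^+$ are then supported on $t^{-i}\bV^+/\bV^+$.

(3) For each alcove $A$, define $\cS_A$ using $\bV\cap\cI_A$ in place of $\bV^+$. This subgroup and its splitting do not change across a wall belonging to $H$. Across any other wall, the intertwiner is invertible by the Artin--Schreier computation in Proposition \ref{intertwiner}, carried out in $\bV$. So all the $\cS_A$ are equivalent. Conjugation by $x_a(r)$ preserves $\cS_A$ whenever $a$ is positive on $A$. This proves (3) when $g$ is a product of root elements.

In general, we may assume that $S$ is open in a finite type closed subscheme of $\Fl_H^\circ$ supported on a Schubert variety. Let $S'\to S$ be the restriction of a Bott--Samelson resolution. Zariski locally on $S'$, the point $y'$ is given by a product of root elements.

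Let $\cE$ be the sheaf of equivalences $\cS_y\to\cS_{y'}$. By (2), it satisfies descent along proper surjections. By (1) and the case already treated, it is an \'etale $\Pic$-torsor on each term of the \v Cech nerve of $S'\to S$. The sheaf $\Pic$ is truncated and its higher homotopy groups are finite. So proper base change applies to these torsors, and the totalization commutes with taking stalks. It follows that the stalk of $\cE$ at a geometric point $s$ of $S$ is $\cE(s)$. This is nonempty, because $s$ lifts to $S'$.
\end{proof}

\subsection{The Weil representation}

\begin{prop}\label{weil}
There is an object $\cW\in\bM(\fG)$ together with an equivalence $\cW|_{\fG_X}\simeq\cS$. These are compatible with extension of $\Lambda$.
\end{prop}

\begin{proof}
For $S\to\fH$, call an object of $\bM(\fG_S)$ a \emph{Weil object} if it is locally equivalent to some $\cS_y$. By Lemma \ref{schrodinger}, Weil objects are locally unique and have automorphism sheaf $\Pic$. So they form a $\BB\Pic$-torsor over $\fH$. We will reduce its structure group to a $p$-primary one.

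Let $\cQ$, $P$ and $m$ be as in Lemma \ref{Q}, and put $\bV_P=L\cV_P$. Let $\fQ\to\fG$ be the classifying stack of the central extension of $L\cQ\cap\bG_k$. Applying $\ct$ to the splitting of Lemma \ref{Q} gives a map $\fQ\to\BB^2\mu_N$. Through $\psi$, it defines an invertible object $\cN\in\bM(\fQ)$ with character $\psi^m$. The agreement with the standard splitting trivializes $\cN$ on $\BB(\cI_k\cap L\cQ)$.

We claim that for $y:S\to X$, restriction to $\BB(\cI_k\cap L\cQ)\times_XS$ is an equivalence
\begin{equation}\label{functional}
\Hom_{\bM(\fQ\times_\fH S)}(\cS_y^{\otimes m},\cN)\xrightarrow{\ \sim\ }D(S).
\end{equation}
Locally, the left side consists of twisted sheaves on $S\times\bV_P\backslash(\bV/\bV^+)^m$.

If $m=1$, the stabilizer of $v$ is $\bV_P\cap\bV^+$, and it acts on the gerbe through $b(-,v)$. Since $\Phi\setminus\Phi_H=P\sqcup-P$, this action is trivial only when $v\in\bV_P+\bV^+$. If $m=2$, then $p=2$ and $\bV_P=\bV$. The stabilizer of $(v,v')$ is $\bV^+$, and it acts through $b(-,v+v')$. This action is trivial only when $v\equiv v'$ modulo $\bV^+$. In both cases the sheaves are supported on the orbit of the origin. This orbit is closed and its stabilizer is pro-unipotent, which proves the claim.

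Let $\cT(S)$ be the space of pairs $(\cW,\phi)$, where $\cW$ is a Weil object and $\phi:\cW^{\otimes m}\to\cN$ is a morphism over $\fQ\times_\fH S$ which corresponds locally to an invertible object under \eqref{functional}. Then $\cT$ is a torsor over $\fH$ under the fibre of
\[\BB\Pic\xrightarrow{\ m\ }\BB\Pic.\]
If $m=1$, this fibre is contractible. If $m=2$, then $p=2$ and $\ell$ is odd. By \eqref{pic}, the fibre is then truncated, and its homotopy sheaves are constant finite $2$-groups.

The map $X\to\fH$ has fibre $\Fl_H^\circ$. By Lemma \ref{acyclic} and induction on the Postnikov tower, restriction $\cT(\fH)\to\cT(X)$ is an equivalence. Over $X$ there is a canonical section, namely $\cS$ with the morphism corresponding to $\Lambda$ under \eqref{functional}. It descends uniquely to $\fH$, and this gives $\cW$. Uniqueness gives the compatibility with extension of $\Lambda$.
\end{proof}

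\subsection{Removing the Heisenberg group}\label{untwist}

\begin{prop}\label{theta}
There is a monoidal equivalence $\Theta$ from the category of objects of $\cD(H_k,\cL')$ supported on $LH^\circ$ to $\cD_k$. It is the identity on $\Loc$ and commutes with extension of $\Lambda$. The stalk of $\cF$ at $y\in\Fl_H^\circ(k)$ vanishes if and only if $\Theta(\cF)$ vanishes on the fibre of $\cX_k\to\Fl_H^\circ$ over $y$.
\end{prop}

\begin{proof}
Suppose first that $n'=1$. Let $f:\fG_X\to\fG$ be the projection. Proposition \ref{weil}, the projection formula and base change give
\[[Y]_\psi=f_\sharp\cS\simeq f_\sharp f^*\cW\simeq\varrho^*[X]\otimes\cW\qquad\text{in }\bM(\fG).\]
So the $2$-functor $\varrho^*(-)\otimes\cW$ induces a monoidal functor $\Theta$ from endomorphisms of $[X]$ to endomorphisms of $[Y]_\psi$. It is the identity on $\Loc$, since the displayed equivalence comes from one over $X$.

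The other assertions are local on $\fH$. There $\cW$ becomes some $\cS_y$, and $X$ becomes $S\times\Fl_H^\circ$. For a finite type closed subscheme $Z\subset\Fl_H^\circ$, the displayed equivalence identifies $[Z]\otimes\cW$ with the object given by the preimage of $Z$ in $\cX_k$. Apply Lemma \ref{schrodinger}(1) to pairs of such subschemes. It identifies the bounded endomorphisms of $[X]$ with the endomorphisms of $[Y]_\psi$ whose support has bounded image in $\Fl_H^\circ$. The latter are bounded by Lemma \ref{schrodinger}(2). Taking the two subschemes to be points gives the assertion on stalks.

For general $n'$, replace $\fH$ and $\fG$ by their products with $\BB^2\mu_{n'}$. The stacks $X$ and $Y$ map to the new factor by the torsor of $n'$-th roots of $\xi$. The map from $Y$ factors through $X$, so $\fG_X$ and $\cS$ are unchanged. Run the same argument and take the summand on which $\mu_{n'}$ acts by $\psi$.
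\end{proof}

\section{Equivalence for the neutral block}\label{final}

In this section we complete the proofs of the results in the introduction. Let $\overline O$ be the integral closure of $O$ in $\overline K$. For an ind-scheme over $\overline O$, let $j$ and $i$ be the inclusions of the generic and special fibres. The nearby cycles functor on twisted sheaves on $\cX_{\overline O}$ with bounded support is $i^*j_*$. The functor $\Psi$ of Theorem \ref{main}(3) is $\Theta^{-1}i^*j_*$.

The categories of lisse sheaves on $\BB T$ over $\overline O$, $\overline K$ and $k$ are equivalent under restriction. Indeed, such a sheaf is constant on each term $T^r$ of the \v Cech nerve of the point, and $R\Gamma(T^r,\Lambda)$ is the same over the three bases. We denote all three categories by $\Loc$.

\subsection{Standard objects in the family}

\begin{lem}\label{family}
For each $w\in\WL$ there is an invertible object $\widetilde\Delta_w\in\cD_{\overline O}$ such that $j^*\widetilde\Delta_w=\Delta_w$ and the stalks of $\Theta^{-1}i^*\widetilde\Delta_w$ vanish outside $I_HwI_H$.
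\end{lem}

\begin{proof}
If $a=\alpha+i$ with $\alpha\in\Phi_\cL$, then $x_a(1)x_{-a}(-1)x_a(1)\in\bG(O)$ represents the reflection in $a$. So $w$ has a representative $\dot w\in\bG(O)$. Conjugation by $\dot w$ carries $\cI_{A_0}$ to $\cI_{wA_0}$. It respects the splittings because $w\xi\equiv\xi$ modulo $n$. A lift of $\dot w$ to the gerbe therefore identifies $[\BB\cI_{A_0}]_\psi$ with $[\BB\cI_{wA_0}]_\psi$.

Compose this identification with the intertwiners along a minimal gallery from $A_0$ to $wA_0$, and shift by $|w|$. The result $\widetilde\Delta_w$ is invertible by Proposition \ref{intertwiner}. Let $a_1,\dots,a_{|w|}$ be the positive affine roots whose walls the gallery crosses. As a twisted sheaf, $\widetilde\Delta_w$ is a shifted $!$-pushforward along
\[\A^{|w|}\to\cX,\qquad(r_1,\dots,r_{|w|})\mapsto x_{a_1}(r_1)\cdots x_{a_{|w|}}(r_{|w|})\,\dot w.\]
On the generic fibre this map is an isomorphism onto the Schubert cell of $w$. On the special fibre its image lies over the Schubert cell of $w$ in $\Fl_H^\circ$. Now apply Proposition \ref{theta}.
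\end{proof}

\subsection{Nearby cycles}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Propositions \ref{fibre} and \ref{chi} and Lemma \ref{commutator}. Part (2) is Proposition \ref{theta}.

Call a twisted sheaf $\cF$ on $\cX_{\overline O}$ with bounded support \emph{acyclic} if $\cF\to j_*j^*\cF$ is an isomorphism. Equivalently, $\cF$ receives no nonzero maps from sheaves supported on the special fibre. The category $\cD_{\overline O}$ acts on twisted sheaves by convolution. Let $\cC\subset\cD_{\overline O}$ consist of the objects whose action preserves acyclic sheaves. It is a stable monoidal subcategory.

The category $\cC$ contains $\Loc$, which acts by tensoring with lisse sheaves. It also contains every invertible object. Indeed, such an object acts by an equivalence, and this equivalence and its inverse preserve the sheaves supported on the special fibre.

The unit is the constant sheaf on a closed section $\Spec\overline O\to\cX_{\overline O}$, so it is acyclic. Hence every object of $\cC$ is acyclic. By smooth base change, it is also the $*$-extension of its generic fibre as an equivariant sheaf. Thus $j^*$ is fully faithful on $\cC$.

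Let $\cC^\circ\subset\cC$ consist of the objects whose generic fibre lies in the neutral block. It contains all the objects $\widetilde\Delta_w\star E$ with $E\in\Loc$. Therefore
\[j^*:\cC^\circ\to\cD^\circ(G_{\overline K},\cL)\]
is a monoidal equivalence, with inverse $j_*$. Since $i^*$ and $\Theta$ are monoidal, so is $\Psi=\Theta^{-1}i^*j_*$. It is the identity on $\Loc$. By Lemmas \ref{family} and \ref{criterion}, it is an equivalence onto $\cD^\circ(H_k,\cL')$, and it preserves standard and costandard objects up to invertible objects of $\Loc$. The functor $\Theta$ and the generators of $\cC^\circ$ are compatible with extension of $\Lambda$, so $\Psi$ is too.

It remains in (3) to show that the twists lie in degree zero. We may take $\Lambda=\kappa$. Invertible objects of $\Loc$ are then shifts of the unit, so
\[\Psi(\Delta_w)=\Delta_w[e_w],\qquad\Psi(\nabla_w)=\nabla_w[-e_{w^{-1}}]\]
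for some integers $e_w$. On both sides, $\Hom^\bullet(\Delta_w,\nabla_w)=H^\bullet(\BB T)$ begins in degree zero. Hence $e_w+e_{w^{-1}}=0$, and $e_s=0$ for every reflection $s$. If $s$ is simple in $\WL$ and $|ws|_\cL>|w|_\cL$, then $\Delta_w\star\Delta_s\cong\Delta_{ws}$ on both sides. This is shown in \cite[\S7.2]{Li}, by an argument valid for any coefficient field. So all the $e_w$ vanish. The standard and costandard objects determine the perverse $t$-structure, so $\Psi$ is $t$-exact.

For (4), the sheaf $j_*\cF\star j_*\cK$ is acyclic because $j_*\cK\in\cC$. Its generic fibre is $\cF\star\cK$, so it equals $j_*(\cF\star\cK)$. Restrict to the special fibre.
\end{proof}

\subsection{Coefficients in the sphere}

\begin{proof}[Proof of Theorem \ref{sphere}]
First let $\Lambda$ be finite. By Lemma \ref{criterion}, the neutral block is unchanged by an extension of algebraically closed fields. Theorem \ref{main} with $N=1$ identifies the neutral blocks in characteristic zero and in any characteristic prime to $n\ell$. So the neutral block does not depend on the ground field.

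Let $p\mid n$. Theorem \ref{main} identifies $\cD^\circ(G,\cL)$ with $\cD^\circ(H,\cL')$. The order of $\cL'$ divides $n'$, and the endoscopic group of $(H,\cL')$ is $H_\cL$. Induction on the number of prime factors of $n$ gives the equivalence. The neutral block of the finite Hecke category is generated by the $\Delta_w\star E$ with $w$ in the finite Weyl group of $H_\cL$, so it is preserved.

Each step commutes with extension of $\Lambda$. The limit along the tower of Section \ref{coeff} gives the theorem for $\Sph$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{braid}]
For $\cK$ in the neutral block, define $\cK_v\in\Loc$ by requiring that $\cK$ and $\Delta_v\star\cK_v$ have the same restriction to $IvI$. Up to a rank one twist, $\cK_v$ corepresents the functor $E\mapsto\Hom(\cK,\nabla_v\star E)$. So the equivalence preserves $\cK_v$ up to a rank one twist.

Take $\cK=\Delta_{w_1}\star\cdots\star\Delta_{w_r}$. Twists can be moved past standard objects, so the image of $\cK$ is a rank one twist of the same product for $H_\cL$. The module underlying $\cK_v$ is
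\[R\Gamma_c(Z_G,\cL)\Bigl[\sum_i|w_i|-|v|\Bigr],\]
and similarly for $H_\cL$. Rank one twists become trivial when the equivariance is forgotten. Comparing the shifts gives the corollary.
\end{proof}

\end{document}
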